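\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\n}{\mathsf n}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\Ac}{A_{\mathrm c}}

\title{The Airy law for ABJM theory and quantum curves\\ through the corner terms of the Moyal expansion}
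\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish a strong Szeg\H{o} type theorem for the spectral determinants $\det(1+e^\mu\rho)$ that arise in ABJM theory and in the quantization of mirror curves. At any fixed Planck constant, the logarithm of the determinant is a cubic polynomial in $\mu$ up to an exponentially small error. This proves the Airy formula for the ABJM partition function on the round sphere, at every level and with the conjectured constant. For quantum curves with positive coefficients and arbitrary Newton polygon, we obtain the Airy formula for the fermionic traces and locate the large eigenvalues with exponential accuracy. For three-term curves, including local $\mathbb P^2$, we also prove the conjectured value of the constant. The method is the splitting of a determinant into a Moyal bulk term and Wiener--Hopf corner terms, which Fagotti and Mari\'c developed for matrices with slowly varying diagonals.
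\end{abstract}

\noindent\textbf{Keywords:} spectral determinant, ABJM theory, quantum curve, Moyal star product, Wiener--Hopf factorization

\tableofcontents

\section{Introduction}

Free fermions on a line appear in several problems that have, at first sight, nothing to do with them. The sphere partition function of the ABJM theory of $N$ M2-branes \cite{ABJM,KWY} is that of $N$ fermions whose kinetic and potential energies both grow linearly \cite{MP}. Gases of the same kind result from quantizing the mirror curve of a toric Calabi--Yau threefold \cite{GHM}. In both cases the partition function is expected to be an Airy function of $N$, up to exponentially small corrections. The statement contains the $N^{3/2}$ growth of the free energy \cite{DMP}, its logarithmic correction and the whole $1/N$ expansion.

The standard argument for it expands the Moyal star product in powers of $\hbar$. But $\hbar$ is not small here: it equals $2\pi k$ at Chern--Simons level $k$. The large parameter is the size of the Fermi sea, which approaches a polygon. Near the corners of that polygon the symbol varies on a fixed scale, and every order of the expansion contributes to the normalization of the Airy function.

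A similar situation was met by Fagotti and Mari\'c \cite{FM} in the study of matrices with slowly varying diagonals. They write the logarithm of the determinant, up to an exponentially small error, as a bulk term plus corner terms. The former is a star function of the symbol and is computed by the Moyal expansion. The latter are determined by a Wiener--Hopf factorization.

In this paper we carry that idea over to the Fermi polygon. Along its edges the Moyal expansion reduces to the first term. At each corner it is summed exactly by a Wiener--Hopf factorization in a strip. The theorems of Ref.~\cite{FM} concern bounded symbols and a sharp cutoff, so they cannot be quoted here, and we prove all the estimates that we need.

\subsection{Notations}
\begin{itemize}
\item $\hat x$ and $\hat p=-i\hbar\partial_x$ act on $L^2(\R)$. We write $z=(x,p)$ and $d\lambda=dx\,dp/(2\pi\hbar)$.
\item For a real linear form $\ell$ on $\R^2$, $\hat\ell=\ell(\hat x,\hat p)$. For $v\in\R^2$, $\ell_v(z)=v\cdot z$.
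\item $W_z=e^{i(p\hat x-x\hat p)/\hbar}$, and $|z\rangle=W_z|0\rangle$ are the normalized coherent states, with $|0\rangle\propto e^{-x^2/2\hbar}$. They satisfy $\int|z\rangle\langle z|\,d\lambda=1$.
\item $X^W$ is the Weyl symbol of $X$, so that $(XY)^W=X^W\star Y^W$.
\item $F(t)=1/(1+e^t)$, and $\widetilde f(\omega)=\int f(x)e^{-i\omega x}dx$.
\item $|\Delta|$ is the area of $\Delta\subset\R^2$. The contour $\R+i0$ passes just above the origin.
\item $\gamma$ is a positive constant that may decrease from line to line.
\end{itemize}

\subsection{Overview of the Airy conjectures}
For a positive trace class operator $\rho$, define $J$ and $Z$ by
\begin{equation}
e^{J(\mu)}=\det(1+e^\mu\rho)=\sum_{N\ge0}Z(N)e^{N\mu}.
\end{equation}
We say that $\rho$ obeys the \emph{Airy law} with parameters $(A,B,C)$ if
\begin{equation}\label{eq:Airy}
Z(N)=e^{A}C^{-1/3}\Ai\bigl(C^{-1/3}(N-B)\bigr)\bigl(1+O(e^{-\gamma\sqrt N})\bigr),\qquad N\to\infty .
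\end{equation}
By an exact transformation of the matrix integral \cite{MP}, the ABJM partition function is $Z(N)$ for
\begin{equation}\label{eq:ABJM}
\rho=\bigl(2\cosh\tfrac{\hat x}2\bigr)^{-1/2}\bigl(2\cosh\tfrac{\hat p}2\bigr)^{-1}\bigl(2\cosh\tfrac{\hat x}2\bigr)^{-1/2},\qquad\hbar=2\pi k .
\end{equation}
The Airy function was found by Fuji, Hirano and Moriyama \cite{FHM} through a formal resummation of the genus expansion. Mari\~no and Putrov \cite{MP} derived it, with $C=2/(\pi^2k)$ and $B=1/(3k)+k/24$, order by order in $\hbar$. On the basis of numerics and series expansions, Hanada et al.\ \cite{Hanada} identified $A$ with the constant map function
\begin{equation}\label{eq:Ac}
\Ac(k)=-\frac{\zeta(3)k^2}{8\pi^2}+2\zeta'(-1)+\frac16\log\frac{4\pi}k+\int_0^\infty\Bigl(\frac1{t\sinh^2t}-\frac1{t^3}+\frac1{3t}\Bigr)\frac{dt}{e^{kt}-1}.
\end{equation}
Formulas for $A$ in related theories were conjectured in Refs.~\cite{HO,MN,Nosaka}. A wider family of Airy conjectures is discussed in Ref.~\cite{BHR}.

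For quantized mirror curves, the conjecture of Grassi, Hatsuda and Mari\~no \cite{GHM,CGM} predicts that $J$ is a cubic polynomial plus exponentially small instanton terms. It also predicts the Airy law and a quantization condition for the eigenvalues. The constant $A$ was conjectured for local $\mathbb P^2$ in Ref.~\cite{GHM}, and for all three-term operators in Refs.~\cite{CGM,Hatsuda}.

On the rigorous side, Kashaev and Mari\~no \cite{KM} proved the trace class property for three-term operators and their perturbations. Laptev, Schimmer and Takhtajan \cite{LST} proved, for three-term operators and local $\mathbb P^1\times\mathbb P^1$, that the number of eigenvalues below $e^E$ is $CE^2(1+o(1))$. Finer information is available in special situations, such as a four-dimensional scaling limit \cite{BGT} or the value $\hbar=2\pi$ \cite{DKS}. We know of no previous proof of \eqref{eq:Airy}, or of the values of $A$ and $B$, at general fixed $\hbar$.

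\subsection{Statement of the problem and organization of the article}
We want $J(\mu)$ as $\mu\to\infty$ at fixed $\hbar$, with an exponentially small error. Our results are of two kinds. Section~\ref{ss:cubic} gives the cubic law, the Airy law and the eigenvalue asymptotics for a general class of operators. Section~\ref{ss:constant} evaluates the constant term when $\rho$ is built from one function of $\hat x$ and one of $\hat p$. The conjectures above are recovered in Section~\ref{ss:examples}. The proofs occupy Sections~\ref{s:corners} and~\ref{s:constant}, and two elementary computations are left to the appendix.

Besides Ref.~\cite{FM}, we borrow three ideas. The division of the Fermi surface into edges and corners, with a formal Baker--Campbell--Hausdorff series at each corner, is due to Ref.~\cite{MP}. Our factorization generalizes the use of Faddeev's quantum dilogarithm in Refs.~\cite{KM,KMZ}. The decay estimates use the argument of Combes and Thomas \cite{CT}.

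\section{Main results}

\begin{definition}[Regular function]
A function $\varphi:\R\to\R$ is \emph{regular} if it extends holomorphically to a strip $|\operatorname{Im}x|<\sigma$ in which $\varphi''=O(e^{-\sigma|x|})$. It then approaches affine functions $\varphi_\pm$ exponentially fast as $x\to\pm\infty$. When $\varphi_+'>\varphi_-'$ we put $\varphi_\infty=\max(\varphi_+,\varphi_-)$.
\end{definition}

\begin{definition}[Density operators]\label{d:rho}
We consider two classes of operators $\rho$, each with a classical energy $H$.
\begin{enumerate}
\item A \emph{Fermi gas} is $\rho=e^{-U(\hat x)/2}e^{-V(\hat p)}e^{-U(\hat x)/2}$, where $U$ and $V$ are regular and
\[
U_\pm(x)=\pm\alpha_\pm x+u_\pm,\qquad V_\pm(p)=\pm\beta_\pm p+v_\pm,\qquad\alpha_\pm,\beta_\pm>0 .
\]
We set $H=U(x)+V(p)$ and $\Delta=[-\alpha_-,\alpha_+]\times[-\beta_-,\beta_+]$.
\item A \emph{quantum curve} is $\rho=\mathsf O^{-1}$, where $\mathsf O=\sum_vc_ve^{\hat\ell_v}$ is a finite form sum with $c_v>0$. The convex hull $\Delta$ of the exponents $v\in\R^2$ must contain $0$ in its interior. We set $H=\log\sum_vc_ve^{\ell_v}$.
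\end{enumerate}
\end{definition}

\begin{definition}[Edges]
The \emph{edge functions} $L_\nu$ are the four affine functions $U_\pm(x)+V_\pm(p)$ for a Fermi gas, and the functions $\ell_v+\log c_v$, with $v$ a vertex of $\Delta$, for a quantum curve. Their gradients are the vertices of $\Delta$, which we order cyclically. For large $E$ the area of the polygon $\{\max_\nu L_\nu\le E\}$ is a quadratic polynomial $\cS(E)$. Its leading coefficient is the area of $\Delta^\circ=\{z:v\cdot z\le1\text{ for all }v\in\Delta\}$.
\end{definition}

\begin{definition}[Corners]\label{d:corner}
Corner $\nu$ corresponds to the side of $\Delta$ joining $\nabla L_\nu$ and $\nabla L_{\nu+1}$. Its \emph{ray} is the half-line from $0$ along the outer normal of that side. Its \emph{adapted coordinates} are obtained by rotating the ray onto the positive $p$ axis.

For a Fermi gas, the \emph{corner energy} $H_\nu$ is obtained from $H$ by replacing the potential that grows along the ray with its asymptote. For a quantum curve, it is obtained by keeping only the exponents on the side. In adapted coordinates
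\[
H_\nu=b_\nu p+\varphi_\nu(x),
\]
where $b_\nu>0$ is the distance from $0$ to the line of the side and $\varphi_\nu$ is regular. The two functions $b_\nu p+\varphi_{\nu,\pm}(x)$ are $L_\nu$ and $L_{\nu+1}$.
\end{definition}

\subsection{The cubic law and the spectrum}\label{ss:cubic}
Set $C=|\Delta^\circ|/(2\pi\hbar)$ and
\begin{equation}\label{eq:N}
\cN(E)=\frac1{2\pi\hbar}\Bigl[\cS(E)-\sum_\nu\frac1{b_\nu}\int(\varphi_\nu-\varphi_{\nu,\infty})\,dx\Bigr]+B_1,
\end{equation}
where $B_1=\hbar|\Delta|/(48\pi)$ for a Fermi gas and $B_1=-\hbar|\Delta|/(24\pi)$ for a quantum curve.

\begin{theorem}\label{t:cubic}
Let $\rho$ be as in Definition~\ref{d:rho}, with any $\hbar>0$. Then $\rho$ is trace class, and there is a polynomial $\cP(\mu)=\frac C3\mu^3+D\mu^2+B\mu+A$ such that
\begin{equation}
\cP'=\cN+\frac{\pi^2C}3,\qquad J(\mu)=\cP(\mu)+O(e^{-\gamma\mu})\quad\text{as }\mu\to\infty .
\end{equation}
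\end{theorem}

\begin{quotation}
\begin{remark}
If the $L_\nu$ have no constant terms, then $\cS(E)=|\Delta^\circ|E^2$ and $D=0$. In general, multiplying $\rho$ by a suitable positive number shifts $\mu$ and removes $D$.
\end{remark}
\end{quotation}

\begin{corollary}[Airy law]\label{c:Airy}
If $\rho$ is normalized so that $D=0$, then \eqref{eq:Airy} holds.
\end{corollary}

The polynomial $\cN$ also locates the individual eigenvalues.

\begin{theorem}\label{t:spectrum}
Let $e^{-E_0}\ge e^{-E_1}\ge\dots$ be the eigenvalues of $\rho$, repeated according to multiplicity. Then
\begin{equation}
\cN(E_j)=j+\tfrac12+O(e^{-\gamma\sqrt j})\quad\text{as }j\to\infty .
\end{equation}
In particular, all but finitely many eigenvalues are simple.
\end{theorem}

\subsection{The constant term}\label{ss:constant}

\begin{definition}[Multipliers]\label{d:mult}
Let $\mathsf m(\omega)$ be even, real on $\R$, and holomorphic and polynomially bounded in a strip around $\R$. For regular $\varphi$ we define $\mathsf m\varphi=\mathsf m(0)\varphi+w$, where
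$\widetilde w=-\omega^{-2}(\mathsf m-\mathsf m(0))\widetilde{\varphi''}$. For $a>0$ we use
\[
\mathsf c_a=\frac{a\omega}2\coth\frac{a\omega}2,\qquad
\mathsf s_a=\frac{a\omega/2}{\sinh(a\omega/2)},\qquad
\mathsf r_a=\frac{1+a^2\omega^2/12-\mathsf c_a}{a\,\omega^4}.
\]
\end{definition}

\begin{quotation}
\begin{remark}\label{r:mult}
Both $\widetilde w$ and $w$ are holomorphic and exponentially decaying in a strip. Hence $\mathsf m\varphi$ is regular, its asymptotes are $\mathsf m(0)\varphi_\pm$, and $\int w=-\frac12\mathsf m''(0)\int\varphi''$. The partial fraction expansion of $\coth$ gives $0\le\mathsf r_a\le a^3/720$ on $\R$.
\end{remark}
\end{quotation}

\begin{theorem}\label{t:constant}
Let $\rho$ be a Fermi gas and $g=\mu-U(x)-V(p)$. Then $J=J_0+J_2-\mathcal R+O(e^{-\gamma\mu})$, where
\begin{equation}\label{eq:terms}
\begin{gathered}
J_0=\int\log(1+e^g)\,d\lambda,\qquad J_2=\frac{\hbar^2}{24}\int g\,\det(\operatorname{Hess}g)\,d\lambda,\\
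\mathcal R=\frac1{4\pi}\sum_\pm\Bigl(\langle U'',\mathsf r_{\beta_\pm\hbar}U''\rangle+\langle V'',\mathsf r_{\alpha_\pm\hbar}V''\rangle\Bigr).
\end{gathered}
\end{equation}
\end{theorem}

\begin{quotation}
\begin{remark}
Up to its coefficient, $J_2$ has the form of the first bulk correction in Ref.~\cite{FM}. All higher orders of the Moyal expansion are contained in $\mathcal R$, which has one term for each corner.
\end{remark}
\end{quotation}

\begin{corollary}[Szeg\H{o} form of the constant]\label{c:Szego}
Suppose that $u_\pm=v_\pm=0$ and that $U-U_\infty$ and $V-V_\infty$ are even. Then
\begin{equation}\label{eq:Szego}
A=\sum_\pm\bigl(\mathcal E_{\beta_\pm\hbar}(U)+\mathcal E_{\alpha_\pm\hbar}(V)\bigr),\qquad
\mathcal E_a(U)=\frac1{16\pi^2}\int_{\R+i0}\coth\frac{a\omega}2\,\frac{\widetilde{U''}(\omega)^2}{\omega^3}\,d\omega .
\end{equation}
\end{corollary}

The next result makes $A$ explicit for many quantum curves, among them all three-term curves and local $\mathbb P^1\times\mathbb P^1$ with any positive mass. Those two cases were brought to a similar form in Refs.~\cite{KM,KMZ}.

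\begin{proposition}\label{p:trapezoid}
Suppose that every exponent of a quantum curve has the form $(t_v,b)$ or $(t_v,-b')$, with fixed $b,b'>0$. Let $P$ and $Q$ be the sums of $c_ve^{t_vx}$ over the first and the second kind. Then $\rho$ has the same eigenvalues as the Fermi gas with
\[
U=\frac{\sinh(b'\hbar\omega/2)}{\sinh((b+b')\hbar\omega/2)}\log P+\frac{\sinh(b\hbar\omega/2)}{\sinh((b+b')\hbar\omega/2)}\log Q,\qquad V=\log(e^{bp}+e^{-b'p}),
\]
where the fractions act as multipliers.
\end{proposition}

\subsection{Examples}\label{ss:examples}

\paragraph{On M2-brane matrix models.}

\begin{example}\label{e:Ac}
If $U_0=\log2\cosh(x/2)$, then $\widetilde{U_0''}=\pi\omega/\sinh\pi\omega$ and
\begin{equation}\label{eq:Acint}
4\,\mathcal E_{\pi k}(U_0)=\frac14\int_{\R+i0}\frac{\coth(kt/2)}{t\sinh^2t}\,dt=\Ac(k).
\end{equation}
\end{example}
\begin{proof}
The integrand is even. The middle expression is therefore the value at $s=0$ of the analytic continuation of $\frac12\int_0^\infty t^{s-1}\coth(kt/2)\sinh^{-2}t\,dt$. Write $\coth(kt/2)=1+2/(e^{kt}-1)$ and subtract the integral in \eqref{eq:Ac}, with a factor $t^s$ inserted. What remains is
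\[
2^{1-s}\Gamma(s)\zeta(s-1)+k^{2-s}\Gamma(s-2)\zeta(s-2)-\tfrac13k^{-s}\Gamma(s)\zeta(s).
\]
As $s\to0$ the poles cancel, and the limit is the sum of the first three terms of \eqref{eq:Ac}.
\end{proof}

\begin{example}\label{e:ABJM}
Take $\hbar=2\pi k$, $U=q\,(U_0(x)+\xi x/2)$ and $V=q'(U_0(p)+\eta p/2)$, with $k,q,q'>0$ and $\xi,\eta\in(-1,1)$. Then $\alpha_\pm=q(1\pm\xi)/2$, $\beta_\pm=q'(1\pm\eta)/2$ and $\int(U-U_\infty)=q\pi^2/6$. Corollaries~\ref{c:Airy} and~\ref{c:Szego} give the Airy law with
\begin{align*}
C&=\frac2{\pi^2kqq'(1-\xi^2)(1-\eta^2)},\\
B&=\frac{\pi^2C}3-\frac1{6k}\Bigl(\frac q{q'(1-\eta^2)}+\frac{q'}{q(1-\xi^2)}\Bigr)+\frac{kqq'}{24},\\
A&=\frac14\sum_\pm\Bigl(q^2\Ac\bigl(kq'(1\pm\eta)\bigr)+q'^2\Ac\bigl(kq(1\pm\xi)\bigr)\Bigr).
\end{align*}
The case $q=q'=1$, $\xi=\eta=0$ is \eqref{eq:ABJM}. Thus \emph{the ABJM partition function obeys \eqref{eq:Airy} for every $k>0$, with}
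\[
C=\frac2{\pi^2k},\qquad B=\frac1{3k}+\frac k{24},\qquad A=\Ac(k).
\]
Other values of the parameters give the constants conjectured for the $N_f$ matrix model \cite{HO}, for the $(q,q')$ models \cite{MN} and for general R-charges \cite{Nosaka}.
\end{example}

\paragraph{On mirror curves.}

\begin{example}
Let the exponents be the vertices $v_\nu$ of $\Delta$, all with coefficient $1$, and put $d_\nu=|\det(v_\nu,v_{\nu+1})|$. Then \eqref{eq:N} reads
\[
\cN(E)=\frac{|\Delta^\circ|}{2\pi\hbar}E^2-\sum_\nu\Bigl(\frac\pi{12\hbar d_\nu}+\frac{\hbar d_\nu}{48\pi}\Bigr).
\]
For local $\mathbb P^2$, where $\mathsf O=e^{\hat x}+e^{\hat p}+e^{-\hat x-\hat p}$, we find $C=9/(4\pi\hbar)$ and $B=\pi/(2\hbar)-\hbar/(16\pi)$, as predicted in Ref.~\cite{GHM}.
\end{example}

\begin{example}
For $\mathsf O=e^{\hat x}+e^{\hat p}+e^{-m\hat x-n\hat p}$ with real $m,n>0$, the constant has the conjectured value
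\begin{equation}\label{eq:Amn}
A=\frac14\Bigl[\Ac\Bigl(\frac\hbar\pi\Bigr)+\Ac\Bigl(\frac{m\hbar}\pi\Bigr)+\Ac\Bigl(\frac{n\hbar}\pi\Bigr)-\Ac\Bigl(\frac{(m+n+1)\hbar}\pi\Bigr)\Bigr].
\end{equation}
\end{example}
\begin{proof}
An element of $SL_2(\R)$, which is unitarily implemented, maps the exponents to $(\frac n{m+n},1)$, $(-\frac m{m+n},1)$ and $(0,-m-n)$. Put $M=m+n+1$ and $y=\hbar\omega/2$. Proposition~\ref{p:trapezoid} gives a Fermi gas that satisfies the hypotheses of Corollary~\ref{c:Szego}, with $\alpha_+=n/M$, $\alpha_-=m/M$, $\beta_+=1$, $\beta_-=M-1$ and
\[
\widetilde{U''}=\frac{\sinh(M-1)y}{\sinh My}\,\frac{\pi\omega}{\sinh\pi\omega},\qquad\widetilde{V''}=\frac{\pi\omega}{\sinh(\pi\omega/M)}.
\]
In the terms of \eqref{eq:Szego} containing $U$ we use
\[
\bigl(\coth y+\coth(M-1)y\bigr)\frac{\sinh^2(M-1)y}{\sinh^2My}=\coth y-\coth My .
\]
In those containing $V$ we replace $\omega$ by $M\omega$. Each of the four resulting integrals is of the form \eqref{eq:Acint}.
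\end{proof}

\section{Bulk and corner terms}\label{s:corners}
We study the Fermi operator $\n=e^\mu\rho\,(1+e^\mu\rho)^{-1}$, whose trace is $J'(\mu)$. Section~\ref{s:constant} will need some uniformity in $\hbar$. We therefore fix an arbitrary $\hbar_0$ and let $\hbar\in(0,\hbar_0]$. The notation $O_*(X)$ stands for $O(\hbar^{-\kappa}X)$ with some fixed power $\kappa$. In Sections~\ref{ss:locality} and~\ref{ss:decomp}, $\gamma$ and the implied constants do not depend on $\hbar$ or $\mu$.

\subsection{Locality of the Fermi operator}\label{ss:locality}
The symbols of $\rho$ and $\rho^{-1}$ vary exponentially. We avoid working with them by realizing $\n$ as a block of an orthogonal projection.

\begin{definition}[System]
A \emph{system} consists of linear forms $\ell_0,\dots,\ell_r$ and functions $f_0,\dots,f_r$. Each $f_j$ is regular or identically $-\infty$, and at least one is regular. Put
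\[
\tau_j(z)=e^{f_j(\ell_j(z))/2},\qquad T_j=e^{f_j(\hat\ell_j)/2},\qquad\tau=(\tau_0,\dots,\tau_r).
\]
The operator $Tu=(T_0u,\dots,T_ru)$ is closed on the intersection of the domains. Let $\cL\subset L^2(\R)^{r+1}$ be the closure of its range and $\Pi$ the orthogonal projection onto $\cL$. The \emph{Fermi operator of the system} is the block $\Pi_{00}$.
\end{definition}

For a Fermi gas we take $T_0=e^{(\mu-U(\hat x))/2}$ and $T_1=e^{V(\hat p)/2}$. Then $\cL=\{(Kw,w):w\in L^2\}$ with $K=T_0T_1^{-1}$, and $KK^*=e^\mu\rho$. For a quantum curve we take $T_0=e^{\mu/2}$ and $T_v=c_v^{1/2}e^{\hat\ell_v/2}$, so that $T^*T=e^\mu+\mathsf O$. In both cases
\begin{equation}\label{eq:block}
\Pi_{00}=\n,\qquad\tau_0^2/|\tau|^2=F(H-\mu).
\end{equation}

The constants in this subsection depend only on $\hbar_0$, the forms $\ell_j$, the width of a common strip and bounds for the $f_j'$ in it. We fix a small $\varepsilon>0$ depending on the same data. A vector $\xi$ is \emph{localized at} $z$ if $\|e^{\hat\ell-\ell(z)}\xi\|=O(1)$ for all $|\ell|\le\varepsilon$. We use two properties of coherent states.
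\begin{enumerate}
\item[(C1)] $\|h(\hat\ell)|z\rangle\|^2$ is the mean of $|h(\ell(z+\zeta))|^2$ over a centred Gaussian $\zeta\in\R^2$ of covariance $\hbar/2$.
\item[(C2)] Up to a phase, $e^{\hat\ell-\ell(z)}|z\rangle=e^{\hbar|\ell|^2/2}|z+\hbar\nabla\ell\rangle$.
\end{enumerate}

\begin{lemma}\label{l:decay}
If $\xi$ and $\xi'$ are localized at $z$ and $z'$, then $\langle\xi,\xi'\rangle$ and $\langle\xi,\Pi\xi'\rangle$ are $O(e^{-\varepsilon|z-z'|})$. The vector $|z\rangle$ is localized at $z$, and so are $\tau_j(z)^{\mp1}T_j^{\pm1}|z\rangle$ when $f_j$ is regular.
\end{lemma}
\begin{proof}
Let $|\ell|\le\varepsilon$. For real $t$ we have $e^{it\hat\ell}\hat\ell_je^{-it\hat\ell}=\hat\ell_j+t\vartheta_j$, with $|\vartheta_j|\le\hbar\varepsilon|\ell_j|$. Hence $e^{it\hat\ell}Te^{-it\hat\ell}=M(t)T$, where $M(t)$ is diagonal with entries
\[
M_j(t)=\exp\tfrac12\bigl(f_j(\hat\ell_j+t\vartheta_j)-f_j(\hat\ell_j)\bigr),
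\]
and $M_j=1$ if $f_j=-\infty$. For small $\varepsilon$, $M$ is holomorphic in $|t|<2$ and $\|M-1\|\le1/4$ there. For real $t$ in this disc $e^{it\hat\ell}\cL=M(t)\cL$, so
\[
e^{it\hat\ell}\Pi e^{-it\hat\ell}=M\Pi(\Pi M^2\Pi)^{-1}\Pi M=:\Pi(t),
\]
with the inverse taken on $\cL$. The right hand side is holomorphic and bounded in the whole disc. The identity $\langle\xi,\Pi\xi'\rangle=\langle e^{i\bar t\hat\ell}\xi,\Pi(t)e^{it\hat\ell}\xi'\rangle$ therefore extends from real $t$ to $t=i$. This gives the bound $O(e^{\ell(z)-\ell(z')})$, which we minimize over $\ell$. The same argument applies with $1$ in place of $\Pi$.

Likewise, $e^{it\hat\ell}T_j^{\pm1}|z\rangle=M_j(t)^{\pm1}T_j^{\pm1}e^{it\hat\ell}|z\rangle$ extends to $|t|<2$. We evaluate at $t=-i$ and use (C2), (C1) and the Lipschitz bound on $f_j$.
\end{proof}

For each $z$, let $j(z)$ be the first index at which $\tau_j(z)$ is maximal. Let $\chi_z$ be the vector with $|\tau(z)|T_{j(z)}^{-1}|z\rangle$ in slot $j(z)$ and zero elsewhere, and let $e_z=T|z\rangle/|\tau(z)|$. By Lemma~\ref{l:decay}, both are localized at $z$.

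\begin{lemma}\label{l:frame}
Every $w\in\cL$ satisfies $w=\int\langle\chi_z,w\rangle e_z\,d\lambda$. In particular, $\cL$ is the closed span of the vectors $T|z\rangle$.
\end{lemma}
\begin{proof}
The Gram kernels of $(\chi_z)$ and $(e_z)$ decay exponentially. By the Schur test, the maps $w\mapsto\langle\chi_z,w\rangle$ into $L^2(\R^2)$ and $h\mapsto\int h(z)e_z\,d\lambda$ from $L^2(\R^2)$ are bounded. So it suffices to take $w=Tu$. Then $\langle\chi_z,w\rangle=|\tau(z)|\langle z|u\rangle$. The vectors $u_R=\int_{|z|<R}\langle z|u\rangle|z\rangle\,d\lambda$ converge to $u$, and $Tu_R$ converges to the stated integral. Since $T$ is closed, the limit is $Tu$.
\end{proof}

\begin{lemma}[Comparison]\label{l:compare}
Consider two systems with the same linear forms and with Fermi operators $\n,\n'$. Suppose that $|\tau-\tau'|\le\delta|\tau|$ on the disc of radius $R$ around $z$, where $\delta\le1/2$. Then
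\[
\langle z_1|\n-\n'|z_2\rangle=O_*(\delta+e^{-\gamma R})\quad\text{for }|z_1-z|,|z_2-z|\le R/4,
\]
and $(\n-\n')^W(z)=O_*(\delta^{1/2}+e^{-\gamma R})$.
\end{lemma}
\begin{proof}
Let $|y-z|\le R/2$. Both $|\tau(y+\zeta)|$ and $|\tau'(y+\zeta)|$ are at most $2|\tau(y)|e^{O(|\zeta|)}$. Splitting the mean in (C1) at $|\zeta|=R/2$, we get
\[
\|(1-\Pi')e_y\|\le\|(T-T')|y\rangle\|/|\tau(y)|=O(\delta+e^{-\gamma R}).
\]
For $j=1,2$, let $\xi_j$ be $|z_j\rangle$ placed in slot $0$. Expand $\Pi\xi_2$ by Lemma~\ref{l:frame}. The coefficient of $e_y$ is $O(e^{-\varepsilon|y-z_2|})$, so $\|(1-\Pi')\Pi\xi_2\|=O_*(\delta+e^{-\gamma R})$. Exchanging the systems gives the same bound for $(1-\Pi)\Pi'\xi_1$. The first claim follows from $\Pi-\Pi'=(1-\Pi')\Pi-\Pi'(1-\Pi)$.

Expanding an operator $X$ in the rank one operators $|z_1\rangle\langle z_2|$ gives
\[
|X^W(z)|\le2\iint|\langle z_1|X|z_2\rangle|\,e^{-|z-(z_1+z_2)/2|^2/\hbar}\,d\lambda(z_1)\,d\lambda(z_2).
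\]
Take $X=\n-\n'$. When both points are within $R/4$ of $z$, use the geometric mean of the first claim and of the bound in Lemma~\ref{l:decay}. Otherwise $|z_1-z_2|\ge R/4$ or $|z-(z_1+z_2)/2|\ge R/8$, and Lemma~\ref{l:decay} suffices.
\end{proof}

The last display also shows that the Weyl symbol of any Fermi operator is $O_*(1)$.

\subsection{Wiener--Hopf factorization at a corner}
Fix a closed strip $y_1\le\operatorname{Im}x\le y_0$ of positive width that contains $\R$. Let $\cG$ be the space of functions that are holomorphic near the strip and $O(e^{-\gamma|x|^2})$ in it, for some $\gamma>0$.

\begin{lemma}\label{l:WH}
Let $g_0$ and $g_1$ be regular.
\begin{enumerate}
\item There is a function $G$, holomorphic and without zeros near the strip, such that $G\cG=\cG$ and
\begin{equation}\label{eq:G}
\log|G(\cdot+iy)|^2=\frac{\sinh\omega(y-y_1)}{\sinh\omega(y_0-y_1)}\,g_0+\frac{\sinh\omega(y_0-y)}{\sinh\omega(y_0-y_1)}\,g_1 .
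\end{equation}
In particular $e^{g_j}=G\overline G$ on the line $\operatorname{Im}x=y_j$.
\item The span of the coherent states is dense in $\cG$ for the norm $\sum_{j=0,1}\|e^{g_j/2}u(\cdot+iy_j)\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
The multipliers in \eqref{eq:G} satisfy $\partial_y^2\mathsf m=\omega^2\mathsf m$, and $\widetilde{g_j''}$ decays exponentially. So the right hand side is harmonic near the closed strip, and it is $O(1+|x|)$. It is the real part of a holomorphic function $2\log G$. Multiplication by $G^{\pm1}$ preserves Gaussian decay.

For real $t$ and $y_1\le y\le y_0$, the domain of $e^{t\hat x-y\hat p/\hbar}$ contains $\cG$, and up to a constant phase
\begin{equation}\label{eq:shift}
e^{t\hat x-y\hat p/\hbar}u=e^{tx}u(x+iy).
\end{equation}
This is clear for $y=0$, and for $t=0$ it is a contour shift. The general case reduces to $t=0$ by conjugation with a function $e^{isx^2}$, $s\in\R$, which preserves $\cG$. For large $t$, the norm in the second claim is thus dominated by $\|Tu\|$, where $T$ is the system of the four operators $e^{\pm t\hat x-y_j\hat p/\hbar}$. Lemma~\ref{l:frame} concludes the proof.
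\end{proof}

\begin{lemma}\label{l:corner}
Let $b>0$ and $a=b\hbar$. Let $\Pi$ project onto the closed span of the vectors
\[
\bigl(e^{g_0(\hat x)/2}u,\ e^{g_1(\hat x)/2}e^{b\hat p/2}u\bigr),\qquad u\text{ coherent}.
\]
Put $\phi=\mathsf s_ag_1-\mathsf c_ag_0$ and let $\theta$ be a real primitive of $\phi$. Then
\begin{equation}\label{eq:cornerop}
\Pi_{00}=e^{-i\theta(\hat x)/a}F(b\hat p)\,e^{i\theta(\hat x)/a}=F(b\hat p+\phi(\hat x)).
\end{equation}
Moreover, for every $x$,
\begin{equation}\label{eq:moments0}
\int p^j\bigl[\Pi_{00}^W(x,p)-F(bp+\phi(x))\bigr]dp=0,\qquad j=0,1 .
\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{l:WH} with $y_0=0$ and $y_1=-a/2$. We may let $u$ range over $\cG$, and then $w=Gu$ ranges over $\cG$ too. In terms of $w$ the vectors are
\[
\bigl(e^{-i\arg G(x)}w,\ e^{-i\arg G(x-ia/2)}e^{b\hat p/2}w\bigr).
\]
By Lemma~\ref{l:frame}, $\cG$ is a core for $e^{b\hat p/2}$. So the subspace is the graph of $e^{b\hat p/2}$ transformed by a diagonal unitary. The projection onto that graph has upper left block $F(b\hat p)$. On $\R$, \eqref{eq:G} and the Cauchy--Riemann equations give $\partial_x\arg G=-\partial_y\log|G|=\phi/a$. This proves \eqref{eq:cornerop}.

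Let $f(x-x')$ be the distributional kernel of $F(b\hat p)$. Since $F'$ is a Schwartz function, so is $yf(y)$. At fixed $x$, the bracket in \eqref{eq:moments0} is the Fourier transform in $y$ of
\[
f(y)\Bigl(e^{-i[\theta(x+y/2)-\theta(x-y/2)]/a}-e^{-iy\theta'(x)/a}\Bigr).
\]
The second factor is $O(y^3)$ at $y=0$ and has polynomially bounded derivatives. The product is therefore a Schwartz function that vanishes at $0$ together with its first derivative.
\end{proof}

The modification of $H$ in Definition~\ref{d:corner} defines a \emph{corner system}, whose Fermi operator we call $\n_\nu$. Rotations of phase space are implemented by unitaries that rotate coherent states and Weyl symbols, so we may use adapted coordinates. We claim that
\begin{equation}\label{eq:nnu}
\n_\nu=F(b_\nu\hat p+\varphi^\star_\nu(\hat x)-\mu),\qquad
\varphi_\nu^\star=\begin{cases}\mathsf c_{b_\nu\hbar}\varphi_\nu&\text{for a Fermi gas with $V$ replaced by $V_\pm$},\\ \mathsf s_{b_\nu\hbar}\varphi_\nu&\text{in all other cases}.\end{cases}
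\end{equation}
When $V$ is replaced, Lemma~\ref{l:corner} applies directly with $g_1$ constant. When $U$ is replaced, substitute $e^{b_\nu\hat p/2}u$ for $u$. By (C2) this does not change the span, and the lemma applies with $g_0$ constant. For a quantum curve, \eqref{eq:shift} shows that the components $T_vu$ are the image of $e^{\varphi_\nu(\hat x)/2}e^{b_\nu\hat p/2}u$ under a fixed isometry. The isometry does not affect $\Pi_{00}$, so the lemma applies with $g_0=\mu$ and $g_1=\varphi_\nu$.

\begin{quotation}
\begin{remark}
Expanding $\mathsf c_a$ in powers of $a$ gives the Bernoulli series of Ref.~\cite{MP}. The factorization replaces that formal series with an operator identity valid for every $\hbar$.
\end{remark}
\end{quotation}

\subsection{Decomposition of the symbol---proof of Theorem~\ref{t:cubic}}\label{ss:decomp}
The bisectors of consecutive rays divide the plane into sectors $\Sigma_\nu$, one around each ray. Let $z_\nu$ be the point with adapted coordinates $(0,\mu/b_\nu)$, and define the corner term
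\[
\cC_\nu=\n_\nu^W-F(H_\nu-\mu).
\]

\begin{proposition}\label{p:decomp}
Let $\mu\ge0$, $z\in\R^2$ and $R=\mu+|z|$. Then
\begin{enumerate}
\item $\langle z|\n-\n_\nu|z'\rangle=O_*(e^{-\gamma R})$ if $z\in\Sigma_\nu$ and $|z'-z|\le\gamma R$;
\item $\cC_\nu(z)=O_*(e^{-\gamma|z-z_\nu|})$;
\item $\n^W(z)=F(H(z)-\mu)+\sum_\nu\cC_\nu(z)+O_*(e^{-\gamma R})$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $z\in\Sigma_\nu$ and fix a small $\gamma_1>0$. We may assume that $R$ is large.

Suppose that $|z|\ge\gamma_1\mu$. On a disc of radius $\gamma R$ around $z$, the replaced potential is exponentially close to its asymptote, or the discarded monomials are exponentially smaller than the largest one. So Lemma~\ref{l:compare} applies to the full system and the corner system, with $\delta=O(e^{-\gamma R})$.

Suppose that $|z|<\gamma_1\mu$. On such a disc $H$ and $H_\nu$ are at most $\mu/2$. We compare each of the two systems with the one that retains only its own $T_0$, whose Fermi operator is $1$.

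In both cases we obtain the first claim. We also find that $(\n-\n_\nu)^W(z)$ and, by \eqref{eq:block}, $F(H-\mu)-F(H_\nu-\mu)$ are $O_*(e^{-\gamma R})$.

By \eqref{eq:nnu}, changing $\mu$ only translates $\cC_\nu$. So we prove the second claim for $\mu=0$, in adapted coordinates and for large $|z|$. If $\pm x\ge\gamma_1|z|$, compare the corner system with the one in which $\varphi_\nu$ is reduced to $\varphi_{\nu,\pm}$. By Lemma~\ref{l:corner}, its Fermi operator is $F(L(\hat x,\hat p))$ for an edge function $L$. Since $L$ is affine, the Weyl symbol is exactly $F(L)$, and $L-H_\nu=O(e^{-\gamma|z|})$. If $|x|<\gamma_1|z|$, then $|H_\nu|\ge\gamma|z|$ on a disc of radius $\gamma|z|$ around $z$. According to the sign of $H_\nu$, we compare with the system that retains only $T_0$ or that omits $T_0$. Their Fermi operators are $1$ and $0$.

The third claim follows, because $|z-z_\nu|\ge\gamma R$ outside $\Sigma_\nu$.
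\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cubic}]
The function $\langle z|\n|z\rangle$ is a Gaussian average of $\n^W$, so it decays exponentially. Since $\n\ge0$, the operator $\n$ is trace class, and then so is $\rho$ (note that $\mathsf O$ is injective). By the Cauchy--Schwarz inequality, $\langle z_1|\n|z_2\rangle$ decays exponentially in both variables. Expanding $\n$ in the operators $|z_1\rangle\langle z_2|$, we get
\begin{equation}\label{eq:trace}
\Tr\bigl(h(\hat x)\n\bigr)=\int h(x)\,\n^W\,d\lambda\qquad\text{for every regular }h .
\end{equation}
The probability density $-F'$ has mean $0$ and variance $\pi^2/3$. Together with \eqref{eq:moments0}, the former fact gives, in adapted coordinates,
\begin{equation}\label{eq:moments}
\int\cC_\nu\,dp=-\frac{\varphi^\star_\nu-\varphi_\nu}{b_\nu},\qquad
\int p\,\cC_\nu\,dp=\frac{(\mu-\varphi_\nu^\star)^2-(\mu-\varphi_\nu)^2}{2b_\nu^2}.
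\end{equation}
The integral $\int\varphi_\nu''$ is the length of side $\nu$ of $\Delta$. Hence $b_\nu\int\varphi_\nu''=2|\Delta_\nu|$, where $\Delta_\nu$ is the triangle spanned by $0$ and that side. We have $\mathsf c_a''(0)=a^2/6$ and $\mathsf s_a''(0)=-a^2/12$. By Remark~\ref{r:mult}, $\int\cC_\nu\,d\lambda$ equals $\hbar|\Delta_\nu|/(12\pi)$ in the first case of \eqref{eq:nnu} and $-\hbar|\Delta_\nu|/(24\pi)$ in the second. For a Fermi gas each case accounts for half of $|\Delta|$. The sum over the corners is thus $B_1$ for both classes.

With $J_0=\int\log(1+e^{\mu-H})\,d\lambda$, Proposition~\ref{p:decomp} now yields
\begin{equation}\label{eq:Jprime}
J'(\mu)=\Tr\n=J_0'(\mu)+B_1+O_*(e^{-\gamma\mu}).
\end{equation}
It remains to evaluate $J_0'=\int F(H-\mu)\,d\lambda$. Let $L=\max_\nu L_\nu$. Comparing the functions in each sector as above,
\[
F(H-\mu)=F(L-\mu)+\sum_\nu\bigl[F(b_\nu p+\varphi_\nu-\mu)-F(b_\nu p+\varphi_{\nu,\infty}-\mu)\bigr]+O(e^{-\gamma(\mu+|z|)}),
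\]
with each bracket written in its adapted coordinates. The bracket integrates over $dx\,dp$ to $-b_\nu^{-1}\int(\varphi_\nu-\varphi_{\nu,\infty})$. The first term integrates to
\[
-\int|\{L\le E\}|\,F'(E-\mu)\,dE=\cS(\mu)+\tfrac{\pi^2}3|\Delta^\circ|+O(e^{-\gamma\mu}).
\]
At fixed $\hbar$ we obtain $J'=\cN+\pi^2C/3+O(e^{-\gamma\mu})$, and we integrate in $\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:trapezoid}]
Apply Lemma~\ref{l:WH} with $y_0=b'\hbar/2$, $g_0=\log Q$, $y_1=-b\hbar/2$ and $g_1=\log P$. Then $|G|^2=e^U$ on $\R$. The asymptotic slopes of $U$ are the endpoints of the intersection of $\Delta$ with the first axis, so $\alpha_\pm>0$. For $u\in\cG$ and $w=Gu$, \eqref{eq:shift} gives
\[
\|\mathsf O^{1/2}u\|^2=\|e^{V(\hat p)/2}w\|^2,\qquad\|u\|^2=\|e^{-U/2}w\|^2 .
\]
Both $\mathsf O$ and $e^{V(\hat p)}$ have bounded inverses, and $\cG$ is a form core for both by Lemma~\ref{l:frame}. So $\mathsf O^{1/2}u\mapsto e^{V(\hat p)/2}w$ extends to a unitary. It carries $\mathsf O^{-1}$ to $e^{-V/2}e^{-U}e^{-V/2}$, which has the same eigenvalues as $e^{-U/2}e^{-V}e^{-U/2}$.
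\end{proof}

\subsection{The quantization condition---proof of Theorem~\ref{t:spectrum}}
Here $\hbar$ is fixed. Since $e^{-\mu}$ is an eigenvalue of $\rho$ exactly when $1/2$ is an eigenvalue of $\n$, we glue the solutions of $\n_\nu\psi=\psi/2$ around the polygon.

\begin{lemma}\label{l:quasi}
There is $\vartheta\in[0,1)$ with the following property. If $\mu$ is large and $\cN(\mu)-\frac12-\vartheta$ is an integer, then $|E_j-\mu|=O(e^{-\gamma\mu})$ for some $j$.
\end{lemma}
\begin{proof}
Let $\ell_\nu$ be the linear part of $L_\nu$. Choose a distribution $\eta_\nu$ with $\hat\ell_\nu\eta_\nu=0$ and $|\langle0|\eta_\nu\rangle|^2=1/|\ell_\nu|$. In rotated coordinates where $\ell_\nu=bp+tx$ with $b>0$, it is a multiple of $e^{-itx^2/(2b\hbar)}$. A Gaussian integral shows that its modulus is $(2b\sqrt{\pi\hbar})^{-1/2}$, independently of $t$.

Let $w_\nu$ be the vertex where $L_\nu=L_{\nu+1}=\mu$. Its adapted abscissa $x_\nu$ does not depend on $\mu$. In adapted coordinates put
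\[
\psi_\nu=W_{w_\nu}\psi_\nu^0,\qquad
\psi_\nu^0(x)=\exp\Bigl(-\frac i{b_\nu\hbar}\int_0^x\bigl[\varphi_\nu^\star(x_\nu+y)-\varphi_{\nu,\infty}(x_\nu)\bigr]dy\Bigr).
\]
This bounded function solves $(b_\nu\hat p+\varphi^\star_\nu-\mu)\psi_\nu=0$. Hence $\n_\nu\psi_\nu=\psi_\nu/2$ as tempered distributions. A small shift of the contour in the integral $\langle z|\psi_\nu\rangle$ gives
\begin{equation}\label{eq:psidecay}
\langle z|\psi_\nu\rangle=O(e^{-\gamma|H_\nu(z)-\mu|}).
\end{equation}
At the two ends of the real axis, $\psi_\nu^0$ approaches $\kappa_\nu\eta_\nu$ and $\kappa'_\nu\eta_{\nu+1}$ exponentially fast. The constants do not depend on $\mu$, and $|\kappa_\nu|=|\kappa_\nu'|$ by our normalization.

The vector $w_{\nu+1}-w_\nu$ lies in the kernel of $\ell_{\nu+1}$, so translation by it fixes $\eta_{\nu+1}$. The Weyl relations give
\[
W_{w_{\nu+1}}\eta_{\nu+1}=e^{\pm i\det(w_\nu,w_{\nu+1})/2\hbar}\,W_{w_\nu}\eta_{\nu+1},
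\]
with the same sign for all $\nu$. Up to sign, the determinants add up to $2\cS(\mu)$. So the $\psi_\nu$ can be rescaled to have the same asymptote on each common edge precisely when $e^{\pm i\cS(\mu)/\hbar}=\prod_\nu\kappa_\nu'/\kappa_\nu$. The right hand side has modulus one, and $\cN-\cS/(2\pi\hbar)$ is constant. This is therefore a condition of the stated form. Assume it and rescale; the moduli of the factors can be chosen independently of $\mu$.

Define $\Psi(z)=\langle z|\psi_\nu\rangle$ for $z\in\Sigma_\nu$, and $\psi=\int\Psi(z)|z\rangle\,d\lambda$. The integral converges by \eqref{eq:psidecay}. For $z\in\Sigma_\nu$, $R=\mu+|z|$ and $|z'-z|\le\gamma R$, we claim that
\[
\Psi(z')=\langle z'|\psi_\nu\rangle+O(e^{-\gamma R}).
\]
If $|z|<\gamma_1\mu$, both terms are $O(e^{-\gamma R})$ by \eqref{eq:psidecay}. Otherwise $z'$ lies in $\Sigma_\nu$ or near a bisector bounding it. There the two solutions are exponentially close to their common asymptote, which proves the claim.

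Lemma~\ref{l:decay} and Proposition~\ref{p:decomp} now give, for $z\in\Sigma_\nu$,
\[
\langle z|(\n-\tfrac12)\psi\rangle=\int\langle z|\n_\nu-\tfrac12|z'\rangle\langle z'|\psi_\nu\rangle\,d\lambda(z')+O(e^{-\gamma R})=O(e^{-\gamma R}).
\]
Thus $\|(\n-\frac12)\psi\|=O(e^{-\gamma\mu})$. In the same way $\langle z|\psi\rangle=\Psi(z)+O(e^{-\gamma R})$. At the midpoint of an edge $|\Psi|$ is bounded below, hence so is $\|\psi\|$. As $\n$ is self-adjoint, $F(E_j-\mu)=\frac12+O(e^{-\gamma\mu})$ for some $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:spectrum}]
For $j\ge j_0$, let $\mu_j$ be the larger solution of $\cN(\mu_j)=j+\frac12+\vartheta$. These points grow like $\sqrt j$ and their spacing is of order $1/\mu_j$. For large $j_0$, Lemma~\ref{l:quasi} thus provides distinct levels $E_j'=\mu_j+O(e^{-\gamma\mu_j})$.

The derivative of $t\mapsto F(\cN^{-1}(t)-\mu)$ has total variation $O(1/\mu)$ on $[j_0,\infty)$. By the midpoint rule, as $\mu\to\infty$,
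\[
\sum_{j\ge j_0}F(\mu_j-\mu)=\int_{j_0+\vartheta}^\infty F(\cN^{-1}(t)-\mu)\,dt+o(1)=\cN(\mu)+\frac{\pi^2C}3-j_0-\vartheta+o(1).
\]
By dominated convergence, the same holds with $E_j'$ in place of $\mu_j$. On the other hand, the sum of $F(E-\mu)$ over all levels is $\Tr\n=\cN(\mu)+\pi^2C/3+o(1)$. The sum over the remaining levels therefore tends to $j_0+\vartheta$. By monotone convergence this is their number. Hence $\vartheta=0$, exactly $j_0$ levels remain, and $E_j'=E_j$ for large $j$.
\end{proof}

\section{The constant term of a Fermi gas}\label{s:constant}
Write $\alpha=\alpha_++\alpha_-=\int U''$ and $\beta=\beta_++\beta_-=\int V''$, so that $|\Delta|=\alpha\beta$ and
\begin{equation}\label{eq:J2}
J_2=\frac\hbar{48\pi}\Bigl(\alpha\int(\mu-V)V''-\beta\int UU''\Bigr).
\end{equation}
Since $J_2'=B_1$, integrating \eqref{eq:Jprime} gives a number $\Theta(U,V,\hbar)$ such that
\begin{equation}\label{eq:Theta}
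J-J_0-J_2+\mathcal R=\Theta+O_*(e^{-\gamma\mu}).
\end{equation}
We first show that $\Theta$ is universal. We then compute it for slowly varying symbols.

\subsection{Variation of the potentials}
\begin{lemma}\label{l:universal}
$\Theta$ does not depend on $U$, $V$ or $\hbar$.
\end{lemma}
\begin{proof}
Join two admissible potentials by a segment $U+th$, $0\le t\le1$. The estimates of Section~\ref{s:corners} are uniform along it. We write $U$ for the current potential and $\pm h_\pm x+h^0_\pm$ for the asymptotes of $h$. Thus $\partial_t\alpha_\pm=h_\pm$.

The operator $K=e^{(\mu-U)/2}e^{-V/2}$ is differentiable in Hilbert--Schmidt norm, with $\partial_tK=-hK/2$. Since $J=\log\det(1+K^*K)$, we have $\partial_tJ=-\Tr(h\n)$. By \eqref{eq:trace} and Proposition~\ref{p:decomp},
\[
\partial_t(J-J_0)=-\sum_\nu\int h\,\cC_\nu\,d\lambda+O(e^{-\gamma\mu}).
\]

Consider a corner where $V$ is replaced by $V_\pm$, and put $a=\beta_\pm\hbar$. We use the first identity in \eqref{eq:moments} and $(\mathsf c_a-1)/a=a\omega^2/12-\omega^4\mathsf r_a$. The corner contributes
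\begin{equation}\label{eq:var1}
\frac1{2\pi a}\int h\,(\mathsf c_aU-U)=-\frac{\hbar\beta_\pm}{24\pi}\int hU''-\frac1{2\pi}\langle h'',\mathsf r_aU''\rangle .
\end{equation}

Consider next a corner where $U$ is replaced by $U_\pm$. Put $a=\alpha_\pm\hbar$ and $w=\mathsf s_aV-V$. Replacing $h$ by its asymptote costs $O(e^{-\gamma\mu})$, by the second claim of Proposition~\ref{p:decomp}. By \eqref{eq:moments}, the corner then contributes
\[
\frac1{2\pi\hbar}\Bigl[\frac{h_\pm^0}{\alpha_\pm}\int w+\frac{h_\pm}{\alpha_\pm^2}(\mu-u_\pm)\int w-\frac{h_\pm}{2\alpha_\pm^2}\int(w^2+2wV)\Bigr].
\]
Write $w=a^2V''/24+w_1''$, where $\widetilde{w_1}=\omega^{-4}(\mathsf s_a-1+a^2\omega^2/24)\widetilde{V''}$. The function $w_1$ decays exponentially. Integration by parts, Plancherel's theorem and the identity $a^2\omega^4\partial_a\mathsf r_a=\mathsf s_a^2-1+a^2\omega^2/12$ give
\[
\int w=\frac{a^2\beta}{24},\qquad\int(w^2+2wV)=\frac{a^2}{12}\int VV''+a^2\langle V'',(\partial_a\mathsf r_a)V''\rangle .
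\]
The contribution is therefore
\begin{equation}\label{eq:var2}
\frac\hbar{48\pi}\Bigl[\beta(h_\pm^0\alpha_\pm-h_\pm u_\pm)+h_\pm\int(\mu-V)V''\Bigr]-\frac{\hbar h_\pm}{4\pi}\langle V'',(\partial_a\mathsf r_a)V''\rangle .
\end{equation}

Now add \eqref{eq:var1} and \eqref{eq:var2} over both signs. The terms containing $\mathsf r_a$ sum to $-\partial_t\mathcal R$. For the others we use
\[
\sum_\pm(h^0_\pm\alpha_\pm-h_\pm u_\pm)=\bigl[hU'-Uh'\bigr]_{-\infty}^{\infty}=\int(hU''-Uh'').
\]
Their sum is
\[
\frac\hbar{48\pi}\Bigl[(h_++h_-)\int(\mu-V)V''-\beta\int(hU''+Uh'')\Bigr]=\partial_tJ_2 .
\]
Integrating in $t$ and letting $\mu\to\infty$, we see that $\Theta$ does not depend on $U$.

Each of $J$, $J_0$, $J_2$ and $\mathcal R$ is invariant under the two substitutions
\[
(U,V,\hbar)\mapsto(V,U(-\,\cdot),\hbar),\qquad(U,V,\hbar)\mapsto(U(\cdot/s),V,s\hbar),\quad s>0 .
\]
For $J$, the first follows from the Fourier transform and $\det(1+KK^*)=\det(1+K^*K)$, and the second from a dilation. For $\mathcal R$, use $\mathsf r_{sa}(\omega/s)=s^3\mathsf r_a(\omega)$. So $\Theta$ does not depend on $V$ or $\hbar$ either.
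\end{proof}

\subsection{Truncated Moyal expansion---proof of Theorem~\ref{t:constant}}
\begin{lemma}\label{l:Moyal}
Fix $U$ and $V$, and let $\Phi=F(H-\mu)$. As $\hbar\to0$, uniformly in $z\in\R^2$ and $\mu\in\R$,
\[
\langle z|\n|z\rangle=\Phi(z)+\frac\hbar4\nabla^2\Phi(z)+O(\hbar^{3/2}).
\]
\end{lemma}
\begin{proof}
Fix $z=(x_0,p_0)$ and put
\[
f=\Phi(z),\qquad X=\tfrac12(U(\hat x)-U(x_0)),\qquad Y=\tfrac12(V(\hat p)-V(p_0)).
\]
Then $T$ is proportional to $(\sqrt f\,e^{-X},\sqrt{1-f}\,e^Y)$. Consider vectors $u$ obtained by applying to $|z\rangle$ a polynomial in $(\hat x-x_0)/\sqrt\hbar$ and $(\hat p-p_0)/\sqrt\hbar$, of bounded degree and with bounded coefficients.

On such vectors, $e^{\pm X}e^{\pm Y}$ agrees with its Taylor expansion through order $\hbar$, up to $O(\hbar^{3/2})$ in norm. To see this, let $\varrho(\hat p)$ be $e^{\pm Y}$ minus its quadratic Taylor polynomial. Then $\varrho(p)=O(|p-p_0|^3e^{O(|p-p_0|)})$ in a fixed strip. For fixed real $t$ and small $\hbar$,
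\[
e^{t(\hat x-x_0)}\varrho(\hat p)u=\varrho(\hat p+it\hbar)\,e^{t(\hat x-x_0)}u=O(\hbar^{3/2}).
\]
Since $e^{\pm X}\le2\cosh t(\hat x-x_0)$ for large $t$, this controls $e^{\pm X}\varrho(\hat p)u$. On the polynomial part, $e^{\pm X}$ is expanded in the position representation.

For these $u$ we have
\[
\bigl(fe^{-X}e^{-Y}u,\ \sqrt{f(1-f)}\,u\bigr)\in\cL,\qquad\bigl((1-f)e^Xe^Yu,\ -\sqrt{f(1-f)}\,u\bigr)\in\cL^\perp .
\]
Applying $\Pi$ to the sum gives the exact identity
\[
\n\bigl[fe^{-X}e^{-Y}+(1-f)e^Xe^Y\bigr]u=fe^{-X}e^{-Y}u .
\]
As formal series through order $\hbar$, we have $e^{\pm X}e^{\pm Y}=\varkappa\,e^{\pm(X+Y)}$. The scalar $\varkappa=1+i\hbar U'(x_0)V'(p_0)/8$ is the same for both signs. Take for $u$ the truncation at order $\hbar$ of the formal series
\[
\varkappa^{-1}\bigl(fe^{-X-Y}+(1-f)e^{X+Y}\bigr)^{-1}|z\rangle .
\]
Since $\|\n\|\le1$, the vector $\n|z\rangle$ equals the truncation of $F(H(z)-\mu+2X+2Y)|z\rangle$, up to $O(\hbar^{3/2})$. To this order, the expectations of $2X+2Y$ and of its square are $\frac\hbar4\nabla^2H$ and $\frac\hbar2|\nabla H|^2$. This gives the claim.
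\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:constant}]
We must show that $\Theta=0$. Fix $U$ and $V$, let $\hbar\to0$, and put $\Lambda=\log(1/\hbar)$. Choose a constant $k_1$ so large that the error in \eqref{eq:Theta} tends to zero at $\mu_1=k_1\Lambda$. There $J_2=O(\hbar\Lambda)$ and $\mathcal R=O(\hbar^3)$. By Lemma~\ref{l:universal},
\[
\Theta=\lim_{\hbar\to0}(J-J_0)(\mu_1).
\]
At $\mu_0=-2\Lambda$, both $J$ and $J_0$ lie between $0$ and $e^{\mu_0}\Tr\rho=e^{\mu_0}\int e^{-H}d\lambda=O(\hbar)$.

Let $\mu_0\le\mu\le\mu_1$. Since $\int\nabla^2\Phi=0$,
\[
J'-J_0'=\int\Bigl(\langle z|\n|z\rangle-\Phi-\frac\hbar4\nabla^2\Phi\Bigr)d\lambda .
\]
We have $0\le\n(\mu)\le\n(\mu_1)$. By Proposition~\ref{p:decomp}, the region $|z|>k_2\Lambda$ therefore contributes $O(\hbar)$ if $k_2$ is large. By Lemma~\ref{l:Moyal}, the remaining disc contributes $O(\hbar^{1/2}\Lambda^2)$. Integrating over $[\mu_0,\mu_1]$ gives $(J-J_0)(\mu_1)=O(\hbar^{1/2}\Lambda^3)$, which tends to zero.
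\end{proof}

\section{Discussion}
The decomposition into bulk and corner terms explains why formal expansions in $\hbar$ gave the right $B$ and $C$ at finite $\hbar$. The trace of the Fermi operator sees each corner only through $\mathsf c_a''(0)$ or $\mathsf s_a''(0)$, so the expansion stops after one correction. The constant $A$ sees the whole multiplier. It is a sum of quadratic forms of Szeg\H{o} type, and the constant map function is the value of such a form on $\log2\cosh(x/2)$.

Several related questions are not settled here. We do not determine the optimal $\gamma$ or the exponentially small terms, which are the enumerative content of the conjecture of Ref.~\cite{GHM}. For a quantum curve whose exponents do not lie on two parallel lines, we prove that $A$ exists but do not evaluate it. General necklace quivers and real masses lead to operators that are not self-adjoint, for which the projection $\Pi$ would need a substitute. Generic squashed spheres are also outside our scope.

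\appendix
\section{Additional details}

\begin{proof}[Proof of Corollary~\ref{c:Airy}]
The function $J(\mu)=\sum_j\log(1+e^{\mu-E_j})$ is holomorphic for $|\operatorname{Im}\mu|<\pi$. For $\operatorname{Re}w\ge0$ we have $|\log(1+w)|=O(\log(1+|w|))$. Hence $J-\cP=O(|\mu|^3)$ for $|\operatorname{Im}\mu|\le\pi/2$ and $\operatorname{Re}\mu\ge1$. On the real axis it is exponentially small. The two-constants theorem, applied in half-discs of radius $\pi/2$, gives $J-\cP=O(e^{-\gamma\operatorname{Re}\mu})$ for $|\operatorname{Im}\mu|\le1$.

Put $\mu_*=\sqrt{(N-B)/C}$ and $\Omega=\cP(\mu_*)-N\mu_*$. Then
\[
Z(N)=\frac1{2\pi}\int_{-\pi}^\pi e^{J(\mu_*+i\theta)-N(\mu_*+i\theta)}d\theta,\qquad
\cP(\mu_*+i\theta)-N(\mu_*+i\theta)=\Omega-C\mu_*\theta^2-\tfrac{iC}3\theta^3 .
\]
The modulus of each factor $1+e^{\mu_*+i\theta-E_j}$ decreases in $|\theta|$. So for $1\le|\theta|\le\pi$ the integrand is $O(e^{\Omega-C\mu_*})$. It follows that
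\[
Z(N)=\frac{e^\Omega}{2\pi}\Bigl(\int_\R e^{-C\mu_*\theta^2-iC\theta^3/3}d\theta+O(e^{-\gamma\mu_*})\Bigr).
\]
The integral is asymptotic to $\sqrt{\pi/(C\mu_*)}$, so the relative error is exponentially small. By the contour representation of $\Ai$, the main term is the one in \eqref{eq:Airy}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:Szego}]
Let $Z_U(s)=\int e^{-sU}dx$, and define $Z_V$ in the same way. Mellin inversion gives
\[
J_0=\frac1{2\pi\hbar}\int_{\operatorname{Re}s=1/2}\frac{\pi e^{s\mu}}{s\sin\pi s}Z_U(s)Z_V(s)\frac{ds}{2\pi i}.
\]
The function
\[
Z_U(s)-\frac1s\sum_\pm\frac1{\alpha_\pm}=\int(e^{-sU}-e^{-sU_\infty})=-s\int(U-U_\infty)+\frac{s^2}2\int(U^2-U_\infty^2)+O(s^3)
\]
is holomorphic and polynomially bounded for $-\gamma\le\operatorname{Re}s\le1/2$. We move the contour past $s=0$ and read off the constant term of the residue. Together with \eqref{eq:terms} and \eqref{eq:J2}, this gives the first formula in \eqref{eq:Szego} with
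\begin{equation}\label{eq:Ea}
4\pi\mathcal E_a(U)=\frac1a\int(U^2-U_\infty^2)-\frac a{12}\int UU''-\langle U'',\mathsf r_aU''\rangle .
\end{equation}
Let $w=U-U_\infty$. It is even, and $\widetilde{U''}=\alpha-\omega^2\widetilde w$. The powers $\omega^{-2}$ and $\omega^{-4}$ integrate to zero along $\R+i0$, while $\frac1{2\pi}\int_{\R+i0}\omega^{-2}\widetilde w\,d\omega=-\frac12\int|x|w$. Therefore
\begin{align*}
\frac1{2\pi}\int_{\R+i0}\frac{\widetilde{U''}^2}{\omega^4}\,d\omega&=\alpha\int|x|w+\int w^2=\int(U^2-U_\infty^2),\\
\frac1{2\pi}\int_{\R+i0}\frac{\widetilde{U''}^2}{\omega^2}\,d\omega&=-2\alpha w(0)+\int w'^2=-\int UU'' .
\end{align*}
We insert these in \eqref{eq:Ea} and use $1/a+a\omega^2/12-\omega^4\mathsf r_a=\frac\omega2\coth\frac{a\omega}2$.
\end{proof}

\end{document}
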